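# THE HARD EDGE OF DIFFUSIONS WITH ONE-SIDED COLLISIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the hard edge scaling limits of squared Bessel diffusions with one-sided collisions, started from arbitrary initial conditions. The limits form a hard edge counterpart of the KPZ fixed point. They are indexed by upper semicontinuous functions on a half-line, and their distributions are Fredholm determinants built from Bessel functions and Brownian hitting times. Special cases give the hard edge laws of the unitary and orthogonal ensembles and of the hard edge Pearcey process. We prove that these functions parametrise exactly the extreme entrance laws of the infinite particle system, and deduce its invariant measures and a variational formula. We then prove universality: for a class of systems with non-polynomial coefficients and any initial condition, the hard edge at macroscopic times is described by the stationary limit. Finally, we show that at the soft edge the squared Bessel system converges to the KPZ fixed point for general initial profiles.

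## 1 Introduction

The exact solution of TASEP from an arbitrary initial condition led to the construction of its scaling limit, the KPZ fixed point [14]. Brownian motions with one-sided collisions have the same limit [15]. In both models the free motion of a particle does not depend on its position.

Assiotis [1] solved a family of position-dependent models, namely diffusions with polynomial coefficients interacting through one-sided collisions. In [1, Section 1.4] he raised two problems about the squared Bessel member of this family. The first, which he singled out as the main one, is to find its hard edge scaling limit, where he predicted new limiting objects. The second is to prove convergence to the KPZ fixed point at a soft edge for general initial conditions.

This paper solves both problems. The hard edge limit remembers a whole function of the initial condition, as the KPZ fixed point does. We show that this function can be recovered from the limit, and that it is the only information which can enter the infinite system from time $-\infty$. We also show that the stationary limit governs the hard edge of systems for which no exact formula is known.

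### 1.1 Models and main results

Fix $\nu\ge0$ and put $\alpha_n=\nu+n-1$. Let $\Omega$ be the compact space of nondecreasing sequences $x=(x_1,x_2,\dots)$ in $[0,\infty]$, with the product topology. A particle at $\infty$ is regarded as absent, and $x$ is *finite* if it has finitely many particles. We write $x|k$ for the first $k$ particles of $x$ and $\mathbf 0$ for the zero sequence. With the convention $x_0=0$, put
$$x^*(t)=\sup_{j\ge0}\,(jt-x_j).$$

For finite $x$ with $x_1>0$, let $\mathsf x(t;x)$ be the solution started from $x$ of
$$d\mathsf x_j=\sqrt{2\mathsf x_j}\,d\mathsf w_j+(\nu+j)\,dt-d\mathfrak l_j .\tag{1.1}$$
The $\mathsf w_j$ are independent standard Brownian motions. The nondecreasing process $\mathfrak l_j$ keeps $\mathsf x_j\le \mathsf x_{j+1}$ and increases only when equality holds. For $N$ particles, $(2\mathsf x_{N+1-k})_k$ is the squared Bessel system of [1], with dimension parameter $2\nu+2$.

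**The infinite system.** For general $x\in\Omega$, define $\mathsf x(t;x)$ as the decreasing limit of $\mathsf x(t;(x+\frac1k)|k)$. This is a Markov process (Section 3.1), whose semigroup we denote by $\mathsf S_t$.

**Theorem 1.1.** *Let $x\in\Omega$ and $T(x)=\liminf_j x_j/j$.*

1. *Almost surely $\mathsf x(\cdot\,;x)$ is continuous on $[0,T(x))$, and on $(0,T(x))$ its particles are positive and solve (1.1). For each $t>T(x)$, $\mathsf x(t;x)=\mathbf 0$ almost surely.*
2. *Let $x^N\to x$ and $T>0$. If $(x^N)^*(T)$ is bounded, then $\mathsf x(\cdot\,;x^N)\to\mathsf x(\cdot\,;x)$ in probability, locally uniformly on $[0,T)$. If $(x^N)^*(T)\to\infty$, then $\mathsf x(t;x^N)\to\mathbf 0$ in probability for each $t>T$.*

**The hard edge limit.** Equation (1.1) is invariant under multiplying space and time by the same constant. Magnifying the origin therefore amounts to observing $\mathsf x(u+t;x)$ for large $u$, with $x$ depending on $u$.

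Let $\mathcal H$ be the space of upper semicontinuous functions $\mathfrak h:[0,\infty)\to[-\infty,\infty]$ with $\mathfrak h(0)\ge0$. We use hypograph convergence: $\mathfrak h_N\to\mathfrak h$ if $\limsup\mathfrak h_N(s_N)\le\mathfrak h(s)$ whenever $s_N\to s$, and for each $s$ some such sequence has $\mathfrak h_N(s_N)\to\mathfrak h(s)$. This makes $\mathcal H$ compact and metrisable. For $T\in(-\infty,\infty]$, put
$$\mathfrak h^*(t)=\sup_{s\ge0}\,(\mathfrak h(s)+ts),\qquad \mathcal H_T=\{\mathfrak h\in\mathcal H:\mathfrak h^*(t)<\infty\text{ for all }t<T\}.$$
The *profile* of $x$ at scale $u$ is the element of $\mathcal H$ given by
$$\mathfrak h[x,u](j/u^2)=\frac{ju-x_j}{u^2},\qquad j\ge0,$$
and equal to $-\infty$ elsewhere. Note that $\mathfrak h[x,u]^*(t)=u^{-2}x^*(u+t)$. The *wedge* $\mathfrak d_{s,h}$ is the smallest element of $\mathcal H$ whose value at $s$ is at least $h$.

For $n_1<\dots<n_m$ and $z\in(0,\infty)^m$, let $\det(\mathbf I-K)_z$ denote the Fredholm series of a kernel $K$ on $\bigcup_r\{n_r\}\times(0,z_r)$. We write $[\zeta^k]$ for the coefficient of $\zeta^k$.

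**Definition 1.2.** Put
$$\mathsf V(n,y;n',y')=\frac{(y-y')^{n-n'-1}}{(n-n'-1)!}\mathbf 1_{y'<y}\mathbf 1_{n'<n},\qquad \mathbf J_n(v,y)=(v/y)^{\alpha_n/2}J_{\alpha_n}(2\sqrt{vy}),$$
$$\mathbf A_n(s,v,y)=\sum_{k\ge0}\frac{y^{\alpha_n+k}}{\Gamma(\alpha_n+k+1)}\,[\zeta^k]\,e^{-v\zeta-s\zeta^2/2}.$$
Let $\mathfrak h\in\mathcal H_T$ and $t<T$. Under $\mathbf E_v$ let $B$ be a standard Brownian motion started at $v$, and let $\tau=\inf\{s\ge0:B(s)\le\mathfrak h(s)+ts\}$. Define
$$\mathbf K^{\mathfrak h}_t(n,y;n',y')=-\mathsf V(n,y;n',y')+\int_0^\infty\mathbf E_v\big[\mathbf A_n(\tau,B(\tau),y);\tau<\infty\big]\,\mathbf J_{n'}(v,y')\,dv .$$

**Theorem 1.3.** *Let $u_N\to\infty$ and $x^N\in\Omega$. Suppose that $\mathfrak h_N=\mathfrak h[x^N,u_N]\to\mathfrak h$ and that $\limsup_N\mathfrak h_N^*(t)<\infty$ for all $t<T$. Then $\mathsf x(u_N+\cdot\,;x^N)$ converges in law, locally uniformly on $(-\infty,T)$, to a continuous Markov process $\mathsf X^{\mathfrak h}$ with semigroup $\mathsf S_t$. Its law $\mu_t^{\mathfrak h}$ at time $t$ is given by*
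$$\mathbb P\big(\mathsf X^{\mathfrak h}_{n_r}(t)\ge z_r,\ r=1,\dots,m\big)=\det(\mathbf I-\mathbf K^{\mathfrak h}_t)_z.\tag{1.2}$$
*Every $\mathfrak h\in\mathcal H_T$ occurs in this way. If instead $\mathfrak h_N^*(t)\to\infty$ for some $t$, then $\mathsf x(u_N+t';x^N)\to\mathbf 0$ in probability for all $t'>t$.*

Every sequence has a subsequence along which $\mathfrak h_N$ converges and $\mathfrak h_N^*(t)$ converges in $[0,\infty]$ for all rational $t$. So the theorem describes all subsequential limits, except at the single time at which the system collapses.

**Classification.** An *entrance law* on $(-\infty,T)$ is a family of probability measures on $\Omega$ with $\mathsf m_s\mathsf S_{t-s}=\mathsf m_t$ and $\mathsf m_t(\{\mathbf 0\})=0$ for all $s<t<T$.

**Theorem 1.4.**

1. *The map $\pi\mapsto\big(\int\mu_t^{\mathfrak h}\,\pi(d\mathfrak h)\big)_{t<T}$ is a bijection from probability measures on $\mathcal H_T$ to entrance laws on $(-\infty,T)$. Moreover, $\mathfrak h[\mathsf X^{\mathfrak h}(-u),u]\to\mathfrak h$ in probability as $u\to\infty$.*
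2. *The invariant probability measures of $\mathsf S_t$ are exactly the mixtures of $\delta_{\mathbf 0}$ and the measures $\mu_\gamma:=\mu_0^{\mathfrak d_{0,\gamma}}$, $\gamma\ge0$.*
3. *Start the systems of Theorem 1.3 at time $-u_N$, driven by one family of two-sided Brownian motions. Then they converge in probability, and the limit depends only on $\mathfrak h$ and the Brownian motions. If $D$ is a countable dense subset of $\{(s,h):h\le\mathfrak h(s)\}$, then for each $t<T$, almost surely,*
$$\mathsf X^{\mathfrak h}_n(t)=\inf_{(s,h)\in D}\mathsf X_n^{\mathfrak d_{s,h}}(t),\qquad n\ge1 .$$

**Universality.** Consider $N$ particles with the same reflection rule, solving
$$d\mathsf y_j=\sqrt{2\mathsf y_j}\,d\mathsf w_j+\big(\nu+j+\mathsf y_j\,\beta_j^N(t,\mathsf y_j)\big)dt-d\mathfrak l_j .\tag{1.3}$$
The functions $\beta_j^N$ are continuous, are $C^1$ in $y$, and satisfy $|\beta_j^N|+|y\,\partial_y\beta_j^N|\le b$ for a constant $b>0$. No regularity in $j$ or $N$ is assumed. Non-polynomial diffusion coefficients are included by a change of variables (Section 2).

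**Theorem 1.5.** *Fix $t>0$ and start (1.3) from arbitrary deterministic positive ordered initial conditions, depending on $N$. There is a bounded deterministic sequence $\gamma_N\ge0$ such that, along any subsequence with $\gamma_N\to\gamma$,*
$$\big(N\mathsf y(t+s/N)\big)_{s\in\mathbb R}\longrightarrow\mathsf X^{\mathfrak d_{0,\gamma}}$$
*in law, locally uniformly. We have $\gamma>0$ whenever $\liminf_N N^{-1}\mathsf y(0)^*\big((1-e^{-bt})/b\big)>0$.*

When $\gamma=0$ the limit is the empty configuration. Thus whenever particles are present on the hard edge scale, their law is universal up to one dilation.

**The soft edge.** Fix $\xi>0$ and $\kappa\in(0,1)$. Define $\omega\in(0,1)$, $\lambda=1-\omega$ and $\eta>0$ by
$$2\xi+\frac\kappa\omega=\frac{(1-\kappa)(2-\omega)}{\lambda^2},\qquad \eta=\frac\omega2\Big(\kappa+\frac{(1-\kappa)\omega^2}{\lambda^2}\Big).\tag{1.4}$$
The first equation has a unique solution, by monotonicity. Together they say that $\Psi'(\omega)=\Psi''(\omega)=0$, where
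$$\Psi(w)=\xi w+\eta/w+\kappa\log w+(1-\kappa)\log(1-w).$$
Since $(w\Psi')''<0$, we have $\Psi'''(\omega)<0$. Put $\varepsilon=(N|\Psi'''(\omega)|/2)^{-1/3}$. Give an index and position $(j,x)$ at time $0$ the coordinates $(r,v)$, and $(n,y)$ at time $1$ the coordinates $(\rho,u)$, where
$$\begin{aligned}j&=N-2\lambda^2\varepsilon^{-2}r,& x&=N\xi+(j-N)/\lambda-v/\varepsilon,\\ n&=\kappa N-2\lambda^2\omega^2\varepsilon^{-2}\rho,& y&=N\eta+\omega(n-\kappa N)/\lambda-\omega^2u/\varepsilon.\end{aligned}\tag{1.5}$$
We call $v$ and $u$ heights.

**Theorem 1.6.** *Let $k_N=o(N)$ be nonnegative integers. Suppose that $x_j^N=\infty$ for $j>N+k_N$ and that $x^N_j$ is constant for $j\le N-k_N$. For $|j-N|\le k_N$ let $\mathfrak f_N(r)$ be the height of $(j,x_j^N)$, and let $\mathfrak f_N=-\infty$ elsewhere on $\mathbb R$. Suppose that $\mathfrak f_N(r)\le C(1+|r|)$ and that $\mathfrak f_N\to\mathfrak f\not\equiv-\infty$ in the hypograph sense.*

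*Then the height of $(n,\mathsf x_n(1;x^N))$, as a function of $\rho$ with $n$ rounded to an integer, converges in finite dimensional distributions to the KPZ fixed point at time $1$ started from $\mathfrak f$.*

### 1.2 Relation to previous results

Our starting point is the finite $N$ formula of [1, Theorem 1.5], which rests on the transition densities found in [2]. Hitting-time representations of such kernels originate in [14] and appear for diffusions in [15] and [1, Theorem 1.6]. The one we use at the soft edge is of this kind. At the hard edge we use a different one, an expansion in Laguerre polynomials whose coefficients involve a walk running away from the wall. The volume formula behind it is classical in the theory of Gončarov polynomials [13].

Earlier hard edge results concern random matrices and non-colliding paths. They include the Bessel kernel [10], its dynamical extensions [3, 11, 19], and the hard edge Pearcey process [7, 12]. For the present model they give the one-particle laws when all particles start at one point, which is the case of a wedge. As far as we know, the limits for general $\mathfrak h$ and Theorems 1.1, 1.4, 1.5 and 1.6 are new.

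The variational formula in Theorem 1.4 is analogous to that of the directed landscape [6]. Eternal solutions of the KPZ fixed point itself are classified in [4, 17]. We do not address the questions on integrable systems in [1, Section 1.5].

### 1.3 On the proofs

An exponential martingale bounds the Laguerre expansion up to the exact time of collapse. With Donsker's theorem, this gives (1.2). Monotonicity gives a converse bound: a configuration with large $x^*$ is soon pushed close to the origin.

This converse makes the profiles of any entrance law tight, so every entrance law is a mixture of limits, as in the ergodic method of Vershik and Kerov (see [16]). Uniqueness of the mixture needs a further idea. The probabilities that the particles are unusually close to the origin encode all moments of $\sup_s(\mathfrak h(s)+ts-B(s))$. This identifies wedges, and monotonicity then identifies every profile.

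For Theorem 1.5 we compare with the solvable system during a short final time interval, in the spirit of [9]. Gaussian concentration shows that the resulting dilation is deterministic. Theorem 1.6 is proved by steepest descent.

**Organisation of the paper.** Section 2 contains examples, and Section 3 the comparison principles and the formula for the kernel. Theorems 1.1 and 1.3 are proved in Section 4. Theorems 1.4, 1.5 and 1.6 are proved in Sections 5, 6 and 7.

## 2 Some examples

**Wedge at the origin.** For $\mathfrak h=\mathfrak d_{0,\gamma}$ we have $\tau=0$ if $v\le\gamma$ and $\tau=\infty$ otherwise. The kernel does not depend on $t$, so the process is stationary. For $n=n'$ the kernel is conjugate to
$$\int_0^\gamma J_{\alpha_n}(2\sqrt{vy})\,J_{\alpha_n}(2\sqrt{vy'})\,dv .$$
Hence for $\gamma>0$, $4\gamma\mathsf X_n(t)$ has the law of the smallest point of the Bessel point process with parameter $\alpha_n$ [10]. In particular it is finite.

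Theorem 1.3 applies with this $\mathfrak h$ and $T=\infty$ whenever
$$u_N\to\infty,\qquad (x^N)^*(2u_N)=O(u_N^2),\qquad u_N^{-2}(x^N)^*(u_N)\to\gamma.\tag{2.1}$$
Indeed, then $\mathfrak h_N(s)\le C-u_Ns$ and $\sup\mathfrak h_N\to\gamma$. For instance, $\mathsf x(t;x)$ converges in law to $\mu_\gamma$ as $t\to\infty$ if $x_j\sim j^2/(4\gamma)$.

**Wedge away from the origin.** If all particles start at one point, the kernel (3.1) with $n=n'$ is that of non-colliding squared Bessel processes started there [1, Section 5]. A wedge $\mathfrak d_{s,h}$ with $s>0$ describes the time window in which they first reach the wall. Its one-particle laws are gap probabilities of the hard edge Pearcey process [7, 12].

**Flat profile.** Let $\mathfrak h\equiv0$ and $t<0$. Girsanov's theorem gives $\mathbf E_v[e^{-\zeta B(\tau)-\zeta^2\tau/2};\tau<\infty]=e^{2tv+\zeta v}$ for small $\zeta$. By Weber's integral, the kernel with $n=n'$ is conjugate to
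$$\int_0^\infty e^{2tv}I_{\alpha_n}(2\sqrt{vy})J_{\alpha_n}(2\sqrt{vy'})\,dv=\frac{e^{(y-y')/2|t|}}{2|t|}\,J_{\alpha_n}\Big(\frac{\sqrt{yy'}}{|t|}\Big).$$
By [8, Proposition 1], $(\mathsf X_n(t)/t)^2$ has the hard edge law of the smallest eigenvalue of the Laguerre *orthogonal* ensemble with exponent $(\alpha_n-1)/2$. In particular, the system started from $x_j=j$ collapses at time $1$, and $(\mathsf x_n(1-\delta)/\delta)^2$ converges to this law as $\delta\downarrow0$.

**Non-polynomial coefficients.** Let $\mathsf a,\mathsf b$ be smooth on $[0,\infty)$ and affine outside a compact set. Assume $\mathsf a>0$ on $(0,\infty)$, $\mathsf a(0)=0$, $\mathsf a'(0)=1$ and $\mathsf b(0)=\nu+1$. Let $\mathsf z_1\le\dots\le\mathsf z_N$ have one-sided collisions and generators $\mathsf a\partial^2+(\mathsf b+(j-1)\mathsf a')\partial$. This is the model of [1] without the polynomial assumption.

Put $\phi(x)=\frac14(\int_0^x\mathsf a^{-1/2})^2$, so that $\mathsf a\phi'^2=\phi$. By Itô's formula, $\mathsf y_j(t)=N\phi(\mathsf z_j(t/N))$ solves (1.3) with $\beta^N_j(y)=N^{-1}(f+jg)(y/N)$, where
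$$\phi\, f(\phi)=\phi'(\mathsf b-\mathsf a')+\mathsf a\phi''-\nu,\qquad \phi\, g(\phi)=\phi'\mathsf a'-1 .$$
The functions $f,g,yf',yg'$ are bounded, so Theorem 1.5 applies.

## 3 Comparison principles and a formula for the kernel

### 3.1 Comparison principles

In the variables $R_j=\sqrt{2\mathsf y_j}$, the system (1.3) becomes
$$dR_j=d\mathsf w_j+b_j(t,R_j)\,dt-d\ell_j,\qquad b_j(t,r)=\frac{\nu+j-1/2}{r}+\frac r2\,\beta^N_j(t,r^2/2).$$
It is solved one particle at a time, as a one-dimensional Skorokhod problem. Zero is not reached, because all Bessel dimensions are at least $2$. Note that $\partial_rb_j\le b$, and that $\partial_rb_j\le0$ for (1.1).

**Lemma 3.1.** *Let $R,R'$ be finite systems with the same noise and with drifts $b_j,b_j'$, where $R'$ has at most as many particles as $R$. Suppose $K,g\ge0$ and $b_j(t,r)-b_j'(t,r')\le K(r-r')+g(t)$ for $r\ge r'$. Then*
$$R_j(t)-R_j'(t)\le\Delta(t):=e^{Kt}\Big(\max_i\,(R_i(0)-R_i'(0))^++\int_0^tg\Big).$$

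*Proof.* Use downward induction on $j$. While $R_j>R_j'+\Delta$, we have $R_j'<R_{j+1}-\Delta\le R_{j+1}'$, so $R'_j$ is not pushed. Hence $d(R_j-R_j'-\Delta)\le K(R_j-R_j'-\Delta)\,dt$ at such times, and Gronwall's lemma applies. ∎

The system (1.1) has the following properties.

- **(P1)** $\mathsf x(t;x)$ is nondecreasing in $x$ and in $\nu$. For a fixed finite number of particles, $\sqrt x\mapsto\sqrt{\mathsf x(t;x)}$ is $1$-Lipschitz in the maximum norm.
- **(P2)** $\mathsf x(t;x\wedge x')=\mathsf x(t;x)\wedge\mathsf x(t;x')$.
- **(P3)** For $c>0$, the processes $\mathsf x(c\,\cdot\,;cx)$ and $c\,\mathsf x(\cdot\,;x)$ have the same law.

It suffices to check these for finite positive configurations. Property (P1) follows from Lemma 3.1, and (P3) is Brownian scaling.

For (P2), let $R,R',R''$ correspond to $x,x',x\wedge x'$. Then $R''\le R\wedge R'$. Assume equality for the index $j+1$. On a maximal interval where $R_j''<R_j\wedge R_j'$, the particle $R_j''$ is not pushed. At the left endpoint it equals $R_j$, say. The drift is decreasing in $r$, so $R_j-R_j''$ cannot increase on this interval, a contradiction.

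If $x^k\downarrow x$, then (P1) gives $\mathsf x(t;x)\le\lim_k\mathsf x(t;x^k)\le\mathsf x(t;x|m)$ for every $m$. Hence $\mathsf x(t;x^k)\downarrow\mathsf x(t;x)$. The flow property of the finite systems therefore passes to all of $\Omega$, and with it the Markov property.

### 3.2 The kernel

Put $g_a(y)=y^ae^{-y}/\Gamma(a+1)$. The generator $\mathsf L_j=x\partial^2+(\nu+j)\partial$ has transition density at time $1$
$$p_j(x,y)=e^{-x}\sum_{k\ge0}\frac{x^k}{k!}\,g_{\alpha_j+k}(y).$$
Define polynomials by $\mathsf q_{j,j}=1$ and $\mathsf q_{i,j}(y)=\int_y^{x_i}\mathsf q_{i+1,j}$ for $i<j$.

In our labelling, [1, Theorem 1.5] states the following. If $x$ has $N$ particles, all positive, and $n_m\le N$, then $\mathbb P(\mathsf x_{n_r}(1;x)\ge z_r\ \forall r)=\det(\mathbf I-K)_z$, where
$$K(n,y;n',y')=-\mathsf V+\sum_{j=n'}^N\partial_y^{\,j-n}p_j(x_j,y)\;\big(e^{-\mathsf L_{n'}}\mathsf q_{n',j}\big)(y').\tag{3.1}$$
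Here $\partial^{-1}$ is integration from $0$, and $e^{-\mathsf L}$ acts on polynomials through its power series. The restriction $n_m\le N$ can be dropped. Indeed, in any term of the Fredholm series which involves a level above $N$, the column of a point on the highest level vanishes.

For $y\le x_i$ we have
$$\mathsf q_{i,j}(y)=\operatorname{Vol}\{y<s_i<\dots<s_{j-1}:\ s_k\le x_k\text{ for all }k\}.\tag{3.2}$$
Let $E_1,E_2,\dots$ be independent standard exponential variables. For $i\ge1$ put
$$S_j=E_i+\dots+E_j,\qquad\tau_i=\min\{j\ge i:S_j>x_j\},\qquad\Phi_i(w)=\mathbf E\big[(1-w)^{\tau_i}e^{wx_{\tau_i}};\tau_i<\infty\big].$$
In the next two results we assume that, for some $\theta\in(0,\frac12]$ and $M\in\mathbb R$,
$$x_j\ge(1+2\theta)j-M\qquad\text{for all }j\ge1.\tag{3.3}$$

**Lemma 3.2.** *On $\{\tau_i<\infty\}$ there is a random variable $U$ such that $U^2\ge e^{\theta^2\tau_i}$, $U\ge|(1-w)^{\tau_i}e^{wx_{\tau_i}}|$ for all $|w|\le\theta/8$, and*
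$$\mathbf E[U^2;\tau_i<\infty]\le e^{\theta(M+|M|/4+1-i)}.$$

*Proof.* Write $\tau=\tau_i$ and $D=x_\tau-\tau+M$, so that $D\ge2\theta\tau$. The process $e^{\theta S_j}(1-\theta)^{j-i+1}$ is a positive martingale of mean one. Since $S_\tau>x_\tau$ and $1-\theta\ge e^{-\theta-\theta^2}$, its value at $\tau$ is at least $e^{\theta D/2-\theta(M+1-i)}$. Thus
$$\mathbf E[e^{\theta D/2};\tau<\infty]\le e^{\theta(M+1-i)}.$$
Since $|(1-w)^\tau e^{wx_\tau}|\le\exp(|w||x_\tau-\tau|+|w|^2\tau)$, we can take $U=e^{\theta D/4+\theta|M|/8}$. ∎

**Proposition 3.3.** *For every $x\in\Omega$ satisfying (3.3), $\mathbb P(\mathsf x_{n_r}(1;x)\ge z_r\ \forall r)=\det(\mathbf I-K)_z$, where*
$$K(n,y;n',y')=-\mathsf V+\sum_{i\ge n'}\sum_{k\ge0}g_{\alpha_n+k}(y)\;[w^k]\frac{\Phi_i(w)}{(1-w)^n}\;L_{i-n'}^{(\alpha_{n'})}(y')\tag{3.4}$$
*and $L_k^{(a)}$ is the Laguerre polynomial. With $C=C(n,n',\nu)$, the term $(i,k)$ is bounded in absolute value by*
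$$C\,y^{\alpha_n}\,\frac{(8y/\theta)^k}{k!}\,e^{y'/2}\,i^{\alpha_{n'}}\,e^{\theta(M+|M|/4-i)}.\tag{3.5}$$

*Proof.* The bound follows from Lemma 3.2, Cauchy's estimate on $|w|=\theta/8$, and the classical inequality $|L_k^{(a)}(y)|\le\binom{k+a}{k}e^{y/2}$ for $a,y\ge0$ [18, (18.14.8)].

First let $x$ be finite and positive. For all $j,n\ge1$,
$$\partial_y^{\,j-n}p_j(x_j,y)=e^{-x_j}\sum_{k\ge0}g_{\alpha_n+k}(y)\,[w^k](1-w)^{j-n}e^{wx_j}.$$
This is clear for $n=j$. It extends to all $n$ because $g_a'=g_{a-1}-g_a$ and the right side vanishes at $y=0$ for $n\ge2$.

Next, $\mathsf q_{i,j}'=-\mathsf q_{i+1,j}$, and summing the power series gives $e^{-\mathsf L_n}(-y)^k/k!=L_k^{(\alpha_n)}(y)$. Taylor expansion at $0$ therefore gives
$$e^{-\mathsf L_{n'}}\mathsf q_{n',j}=\sum_{i=n'}^j\mathsf q_{i,j}(0)\,L^{(\alpha_{n'})}_{i-n'} .$$
By (3.2), $e^{-x_j}\mathsf q_{i,j}(0)=\mathbf P(\tau_i=j)$. Substituting these three identities in (3.1) proves (3.4).

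For general $x$, the configurations $(x+\frac1k)|k$ satisfy (3.3), and their hitting times are eventually equal to $\tau_i$. By the $L^2$ bound of Lemma 3.2, the functions $\Phi_i$ converge. By (3.5), the kernels converge boundedly on bounded sets, so the Fredholm series converge by Hadamard's inequality. The corresponding events decrease to the event in the statement. ∎

## 4 Proof of Theorems 1.1 and 1.3

### 4.1 Convergence at one time

**Lemma 4.1.** *Let $\mathfrak h_N\to\mathfrak h$ in the hypograph sense on $[0,\infty)$, and let $f_N\to f$ locally uniformly, with $f$ continuous. For $v$ outside a countable set depending only on $\mathfrak h$ and $f$,*
$$\inf\{s:v+f_N(s)<\mathfrak h_N(s)\}\longrightarrow\inf\{s:v+f(s)\le\mathfrak h(s)\}\quad\text{in }[0,\infty].$$

*Proof.* Call these times $\tau_N$ and $\tau$. Put $m(s)=\max_{[0,s]}(\mathfrak h-f)$, and exclude the values of $m$ at rational points. If $s<\tau$ is rational then $m(s)<v$, so eventually $\tau_N\ge s$. If $s>\tau$ is rational then $m(s)>v$. Approximating a maximiser, as in the definition of hypograph convergence, gives $\limsup\tau_N\le s$. ∎

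**Proposition 4.2.** *Let $u_N\to\infty$, $\mathfrak h_N=\mathfrak h[x^N,u_N]\to\mathfrak h$, $T\in\mathbb R$ and $m=\limsup\mathfrak h_N^*(T)<\infty$. For $t<T$, the law of $\mathsf x(u_N+t;x^N)$ converges to a measure $\mu_t^{\mathfrak h}$ satisfying (1.2). Moreover, with $C=C(n,n',\nu,T-t)$,*
$$|\mathbf K_t^{\mathfrak h}+\mathsf V|(n,y;n',y')\le C\,y^{\alpha_n}e^{(T-t)m}\qquad\text{for }y,y'\le1.\tag{4.1}$$
*In particular $\mu_t^{\mathfrak h}(x_1=0)=0$.*

*Proof.* Replacing $u_N$ by $u_N+t$ replaces $\mathfrak h(s)$ by $\mathfrak h(s)+ts$ and $T$ by $T-t$. So we may take $t=0$.

Write $u=u_N$ and $x=x^N/u$. By (P3) we must find the limit of $u\,\mathsf x(1;x)$. Condition (3.3) holds with $\theta=T/(2u)$ and $M=u\,\mathfrak h_N^*(T)$. After a change of variables and a conjugation, the relevant kernel is $u^{n-n'-1}K(n,y/u;n',y'/u)$. It equals
$$-\mathsf V+\frac1u\sum_{i\ge n'}\sum_{k\ge0}\frac{e^{-y/u}y^{\alpha_n+k}}{\Gamma(\alpha_n+k+1)}\;[\zeta^k]\frac{\Phi_i(\zeta/u)}{(1-\zeta/u)^n}\;u^{-\alpha_{n'}}L^{(\alpha_{n'})}_{i-n'}(y'/u).\tag{4.2}$$
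Write the sum over $i$ as an integral over $v$, with $i=\lceil vu\rceil$. By the Mehler–Heine formula, the last factor tends to $\mathbf J_{n'}(v,y')$.

Put $W_j=j-S_j$ for $j\ge i$ and $W_j=i-1$ for $0\le j<i$. Since $x_j\ge0$, the time $\tau_i$ is the first $j\ge0$ with
$$W_j/u<(j-x_j)/u=\mathfrak h_N(j/u^2).$$
By Donsker's theorem, in a Skorokhod coupling, $W_{\lfloor su^2\rfloor}/u$ converges locally uniformly to a Brownian motion $B$ started at $v$. By Lemma 4.1 and Fubini's theorem, for almost every $v$ we have $\tau_i/u^2\to\tau$ almost surely.

Since $x$ is nondecreasing, $S_{\tau_i-1}\le x_{\tau_i}<S_{\tau_i}$, where $S_{i-1}=0$. Hence $(\tau_i-x_{\tau_i})/u\to B(\tau)$ on $\{\tau<\infty\}$. Lemma 3.2 gives uniform integrability, and shows that $\mathbf P(Au^2<\tau_i<\infty)\to0$ as $A\to\infty$, uniformly in $N$. Therefore
$$\Phi_i(\zeta/u)\longrightarrow\mathbf E_v\big[e^{-\zeta B(\tau)-\zeta^2\tau/2};\tau<\infty\big],\qquad|\zeta|\le T/16 .$$
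By Fatou's lemma, the expectation of the absolute value on the right is at most $e^{T(m-v/2)}$. So coefficients may be extracted and summed under the expectation.

By (3.5) and dominated convergence, (4.2) converges to $\mathbf K_0^{\mathfrak h}$, boundedly on bounded sets, and (4.1) holds. The Fredholm series converge by Hadamard's inequality. Their limit is continuous in $z$ and $\Omega$ is compact, so the laws converge. ∎

Every $\mathfrak h\in\mathcal H_T$ is such a limit. Put $x_j^u=0$ for $j\le u\,\mathfrak h(0)$, and otherwise
$$x^u_j=\Big(\inf_{s\ge j/u^2}\big(u^3s-u^2\mathfrak h(s)\big)\Big)^+.\tag{4.3}$$
In the first range of $j$ the profile equals $j/u$. In the second, its value at $s'=j/u^2$ is at most $\sup_{s\ge s'}(\mathfrak h(s)-u(s-s'))$. For fixed $s>0$ and large $u$, its value at $j=\lfloor su^2\rfloor$ is at least $\mathfrak h(s)-1/u$. Hence $\mathfrak h[x^u,u]\to\mathfrak h$, and $\limsup_u\mathfrak h[x^u,u]^*(t)\le\mathfrak h^*(t)$ for $t<T$.

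This has three consequences. First, (4.1) holds with $m=\mathfrak h^*(T)$ whenever $\mathfrak h\in\mathcal H_{T'}$ for some $T'>T$. Second, $\mu_t^{\mathfrak h}$ is stochastically nonincreasing in $\mathfrak h$, because $x^u$ is nonincreasing in $\mathfrak h$. Third, by a diagonal argument, $\mathfrak h\mapsto\mu_t^{\mathfrak h}$ is continuous on $\{\mathfrak h^*(t')\le m\}$ for $t<t'$.

### 4.2 Two estimates on the influence of distant particles

**Lemma 4.3.** *Let $0<t<T$ and $z>0$. There are $C,c>0$ such that, if $A\ge0$ and $x_j\ge Tj+A$ for all $j\ge1$, then*
$$\mathbb P\Big(\inf_{s\le t}\mathsf x_1(s;x)<z\Big)\le Ce^{-cA}.$$

*Proof.* We may assume that $x$ is finite and positive. After first entering $(0,z]$, the particle $\mathsf x_1$ is dominated by a free $\mathsf L_1$-diffusion started at $z$. By Markov's inequality, it then lies below $z'=2(z+(\nu+1)t)$ at time $t$ with probability at least $\frac12$. So it suffices to bound $\mathbb P(\mathsf x_1(t;x)<z')$. Apply (P3) and Proposition 3.3 with $M=-A/t$. By (3.5), the kernel is $O(e^{-cA})$. ∎

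**Lemma 4.4.** *For $n\ge1$ and $\epsilon>0$ there is $C$ with the following property. If $0<t<t'$, $K\ge C/(t'-t)$ and $x^*(t)>Kt'^2$, then*
$$\mathbb P\big(\mathsf x_n(t';x)\le C/K\big)\ge1-\epsilon.$$

*Proof.* Choose $k$ with $kt-x_k>Kt'^2$. Put $A=kt'-x_k$, $c=A/t'^2$ and $u=ct'$. Then $c\ge K$, $u\ge C$ and $A\ge k(t'-t)$.

Let $\tilde x$ consist of $k$ particles at $cx_k$. The profile $\mathfrak h[\tilde x,u]$ has maximum $cA/u^2=1$. It equals $-\infty$ to the right of
$$\frac k{u^2}=\frac{k}{cA}\le\frac1{K(t'-t)}\le\frac1C .$$
By Proposition 4.2, as $C\to\infty$ the law of $\mathsf x(u;\tilde x)$ tends to $\mu_1$, uniformly over all choices. Under $\mu_1$ the $n$-th coordinate is finite. So $\mathbb P(\mathsf x_n(u;\tilde x)\le C)\ge1-\epsilon$ for large $C$. Since $cx\le\tilde x$, the result follows from (P1) and (P3). ∎

Taking $\epsilon=\frac12$, we obtain for any random $Z\in\Omega$ independent of the noise
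$$\mathbb P\big(Z^*(t)>Kt'^2\big)\le2\,\mathbb P\big(\mathsf x_n(t';Z)\le C_n/K\big),\qquad K\ge C_n/(t'-t).\tag{4.4}$$

### 4.3 Completion of the proofs

*Proof of Theorem 1.1.* We have $x^*(t)<\infty$ for $t<T(x)$ and $x^*(t)=\infty$ for $t>T(x)$. Both statements about collapse therefore follow from Lemma 4.4.

For the rest, define $x^{(k)}_j=x_{j\vee(k+1)}$. Then $x=(x|k)\wedge x^{(k)}$, so by (P2),
$$\mathsf x(s;x)=\mathsf x(s;x|k)\wedge\mathsf x(s;x^{(k)}).\tag{4.5}$$
If $x^*(T)\le m$ and $t<T'<T$, then $x^{(k)}_j\ge T'j+(T-T')k-m$. By Lemma 4.3 and the Borel–Cantelli lemma, $\inf_{s\le t}\mathsf x_1(s;x^{(k)})\to\infty$ almost surely. So on $[0,t]$ each particle agrees, for large $k$, with the corresponding particle started from $x|k$.

This reduces part 1 to finite $x$, possibly with $x_1=0$. Continuity then follows from (P1). At each fixed positive time all particles are positive, by Proposition 3.3 with $z\downarrow0$. From that time on they solve (1.1), by the flow property.

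For part 2, apply (4.5) to $x^N$. If $x$ has infinitely many particles, take $k$ large. Otherwise take $k$ to be their number, so that $x^N_{k+1}\to\infty$. In both cases, for any prescribed $A$ and all large $N$, we get $(x^N)^{(k)}_j\ge T'j+A$ for all $j$. By Lemma 4.3, the second term in (4.5) is then above any given level with high probability. The first converges uniformly, by (P1). ∎

*Proof of Theorem 1.3.* Let $t_0<t<t'<T$ and $Z^N=\mathsf x(u_N+t_0;x^N)$. By Proposition 4.2, $Z^N$ converges in law to some $Z$ with law $\mu^{\mathfrak h}_{t_0}$. Since $\mu_{t'}^{\mathfrak h}(x_1=0)=0$, (4.4) shows that $(Z^N)^*(t-t_0)$ is tight as $N\to\infty$.

By Skorokhod's representation and Theorem 1.1, $\mathsf x(\cdot\,;Z^N)$ converges in law to the continuous process $\mathsf x(\cdot\,;Z)$, locally uniformly on $[0,t-t_0)$. This proves the convergence. Every $\mathfrak h$ occurs by (4.3), and the statement about collapse follows from Lemma 4.4. ∎

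## 5 Proof of Theorem 1.4

### 5.1 Existence of the representation

Let $(\mathsf m_t)$ be an entrance law. Let $Z_u$ have law $\mathsf m_{-u}$ and put $\mathfrak g_u=\mathfrak h[Z_u,u]$. For $t<t'<T$ and large $K$ and $u$, (4.4) gives
$$\mathbb P\big(\mathfrak g_u^*(t)>K(1+t'/u)^2\big)\le2\,\mathsf m_{t'}(x_n\le C_n/K).$$
The right side tends to $2\,\mathsf m_{t'}(\{\mathbf 0\})=0$ as $K\to\infty$ and then $n\to\infty$. So $\mathfrak g_u^*(t)$ is tight as $u\to\infty$, for every $t<T$.

The space $\mathcal H$ is compact, and $\mathfrak h\mapsto\mathfrak h^*(t)$ is lower semicontinuous. Hence $\mathfrak g_u$ has subsequential limits in law, and each such limit $\mathfrak g$ lies in $\mathcal H_T$. By Skorokhod's representation and Proposition 4.2,
$$\mathsf m_t=\mathbb E\,\mu_t^{\mathfrak g},\qquad t<T.\tag{5.1}$$
Conversely, every mixture of the $\mu_t^{\mathfrak h}$ is an entrance law, by Theorem 1.3.

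### 5.2 Recovering the profile

Let $B$ be a standard Brownian motion from $0$, independent of everything else, and put
$$\mathsf M_t(\mathfrak h)=\sup_{s\ge0}\big(\mathfrak h(s)+ts-B(s)\big)\ge0.$$

**Lemma 5.1.** *Let $\mathfrak h\in\mathcal H_T$, $t<T$ and $p=\nu+n$. Then*
$$\lim_{z\downarrow0}z^{-p}\mu_t^{\mathfrak h}(x_n<z)=\frac{\mathbf E\,\mathsf M_t(\mathfrak h)^p}{\Gamma(p+1)^2}.$$
*If $T=\infty$, then also $\mu_t^{\mathfrak h}(x_n<z)\le C_nz^pe^{\mathfrak h^*(t+1)}$ for $z\le1$.*

*Proof.* The bounds in the proof of Proposition 4.2 allow us to let $y,y'\to0$ under the integral. This gives
$$y^{-\alpha_n}\mathbf K_t^{\mathfrak h}(n,y;n,y')\longrightarrow\frac1{\Gamma(p)^2}\int_0^\infty v^{p-1}\,\mathbf P(\mathsf M_t(\mathfrak h)\ge v)\,dv .$$
The trace term in the Fredholm series gives the stated limit, and the remaining terms are $O(z^{2p})$. The inequality follows from (4.1) and Hadamard's inequality if $z^pe^{\mathfrak h^*(t+1)}\le1$, and is trivial otherwise. ∎

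**Proposition 5.2.** *If $\mathsf m_t=\mu_t^{\mathfrak h}$, then every subsequential limit $\mathfrak g$ equals $\mathfrak h$ almost surely.*

*Proof.* **Step 1: wedges.** Let $\mathfrak h=\mathfrak d_{s,h}$ and $T=\infty$, where $h\ge0$ if $s=0$. We show that $\mathfrak g(s)=h$.

Here $\mathsf M_t(\mathfrak h)=(h+ts-B(s))^+$. By (5.1), Lemma 5.1 and Fatou's lemma,
$$\mathbb E\,\mathsf M_t(\mathfrak g)^{\nu+n}\le\mathbb E\,\mathsf M_t(\mathfrak h)^{\nu+n}\qquad(n\ge1,\ t\in\mathbb R).\tag{5.2}$$
So $\mathsf M_t(\mathfrak g)$ has all exponential moments. The supremum defining $\mathfrak g^*(t)$ is attained, and therefore $\mathbb P(\mathsf M_t(\mathfrak g)\ge\mathfrak g^*(t)\mid\mathfrak g)\ge\frac12$. Hence $\mathfrak g^*(t)$ also has all exponential moments.

The inequality in Lemma 5.1 now permits dominated convergence, so equality holds in (5.2). The laws of $\mathsf M_t(\mathfrak g)$ and $\mathsf M_t(\mathfrak h)$, weighted by $x^{\nu+1}$, thus have equal moments and are determined by them. So the two laws agree, for every $t$.

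It follows that $\mathsf M_t(\mathfrak g)-ts$ converges in law to $h-B(s)$ as $t\to\infty$. If $\mathfrak g(s')>-\infty$ for some $s'>s$, this variable tends to $+\infty$. So almost surely $\mathfrak g=-\infty$ on $(s,\infty)$. Upper semicontinuity then gives $\mathsf M_t(\mathfrak g)-ts\downarrow\mathfrak g(s)-B(s)$.

Thus $\mathfrak g(s)-B(s)$ has the law of $h-B(s)$. Since $B$ is independent of $\mathfrak g$, comparing characteristic functions gives $\mathfrak g(s)=h$.

**Step 2: the lower bound.** Let $\mathfrak h\in\mathcal H_T$ and $h\le\mathfrak h(s)$. Then $\mu_{-u}^{\mathfrak h}$ is stochastically below $\mu_{-u}^{\mathfrak d_{s,h}}$, so its profile is stochastically larger. Hypograph limits preserve order, so Step 1 gives $\mathfrak g(s)\ge h$ almost surely. Apply this to a countable dense subset of the hypograph of $\mathfrak h$. The hypograph of $\mathfrak g$ is closed, so $\mathfrak g\ge\mathfrak h$ almost surely.

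**Step 3: equality.** Fix $t<T$. By Step 2, $\mu_t^{\mathfrak g}(x_1<z)\ge\mu_t^{\mathfrak h}(x_1<z)$. By (5.1) the two sides have the same mean, so almost surely they agree for all rational $z$. We also have $\mathsf M_t(\mathfrak g)\ge\mathsf M_t(\mathfrak h)$. Lemma 5.1 therefore gives, for almost every $\mathfrak g$,
$$\mathsf M_t(\mathfrak g)=\mathsf M_t(\mathfrak h)\quad\text{for almost every }B.$$

Suppose such a $\mathfrak g$ has $\mathfrak g(s_0)>\mathfrak h(s_0)$. The function $\mathfrak h(s)+ts$ is upper semicontinuous and tends to $-\infty$ at least linearly. So it lies strictly below some continuous, eventually constant $f$ with $f(s_0)<\mathfrak g(s_0)+ts_0$.

With positive probability, $f(0)+B(s)$ stays above $\mathfrak h(s)+ts$ for all $s$ and lies below $\mathfrak g(s_0)+ts_0$ at $s_0$. To see this, use the support theorem on a long compact interval and the linear decay afterwards. On this event $\mathsf M_t(\mathfrak h)\le f(0)<\mathsf M_t(\mathfrak g)$, a contradiction. ∎

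### 5.3 Completion of the proof

*Part 1.* Proposition 5.2 says that $\mathfrak h[\mathsf X^{\mathfrak h}(-u),u]\to\mathfrak h$ in probability. So for the mixture with measure $\pi$, the law of $\mathfrak g_u$ converges to $\pi$. This gives injectivity, and (5.1) gives surjectivity.

*Part 2.* The measures listed are invariant. Conversely, since $\mathbf 0$ is absorbing, it suffices to consider an invariant measure with no atom there. It is a constant entrance law with $T=\infty$.

By uniqueness, its measure $\pi$ is invariant under $\mathfrak h(s)\mapsto\mathfrak h(s)+s$. So the nondecreasing sequence $\mathfrak h^*(k)$, $k\in\mathbb N$, is identically distributed, and hence almost surely constant. This forces $\mathfrak h=-\infty$ on $(0,\infty)$.

*Part 3.* Take two sequences of systems as in the statement, with limiting profiles $\mathfrak h,\mathfrak h'$ and possibly different starting times. Let $(\mathsf X,\mathsf X')$ be a joint subsequential limit in law.

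By (P2), the minimum of the two systems is again a solution once both have started. Since $(x\wedge x')^*=x^*\vee x'^*$, the argument in the proof of Theorem 1.3 shows that the marginals of $\mathsf X\wedge\mathsf X'$ form an entrance law. The profile of $\mathsf X(-u)\wedge\mathsf X'(-u)$ is the maximum of the two profiles, so it converges in probability to $\mathfrak h\vee\mathfrak h'$. By (5.1), $\mathsf X(t)\wedge\mathsf X'(t)$ has law $\mu_t^{\mathfrak h\vee\mathfrak h'}$.

If $\mathfrak h=\mathfrak h'$, this forces $\mathsf X=\mathsf X\wedge\mathsf X'=\mathsf X'$. So the systems are Cauchy in probability, and their limit does not depend on the approximating sequence.

For general $\mathfrak h,\mathfrak h'$, the approximations (4.3) give $\mathsf X^{\mathfrak h\vee\mathfrak h'}\le\mathsf X^{\mathfrak h}\wedge\mathsf X^{\mathfrak h'}$. The marginals agree, so equality holds.

Finally, let $\mathfrak h_k$ be the maximum of the wedges at the first $k$ points of $D$. Then $\mathfrak h_k\le\mathfrak h$ and $\mathfrak h_k\to\mathfrak h$. So $\mathsf X^{\mathfrak h_k}(t)$ decreases to a limit which is at least $\mathsf X^{\mathfrak h}(t)$ and has the same law. This proves the variational formula. ∎

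## 6 Proof of Theorem 1.5

Put $\sigma_c(t)=(1-e^{-ct})/c$. If $\beta\equiv c$, the system (1.3) has the law of $e^{ct}\mathsf x(\sigma_c(t);\mathsf y(0))$. By Lemma 3.1, from any fixed time onwards $\mathsf y$ lies between the systems with $\beta\equiv-b$ and $\beta\equiv b$ started from the same configuration. Put
$$\delta=N^{-1/4},\qquad Y=\mathsf y(t-\delta).$$

**Step 1: $Y^*(3\delta)/(N\delta^2)$ is tight.** Compare $\mathsf y$ from below with $N$ particles started at zero and $\beta\equiv-b$. Since $(\mathbf 0|N)^*(u)=Nu$, condition (2.1) holds with $u_N=N\sigma_{-b}(t+4\delta)$. By (P3) and Proposition 4.2, $1/(N\mathsf y_1(t+4\delta))$ is tight.

Now compare from above, starting at time $t-\delta$. For large $N$ we have $\sigma_b(5\delta)\in[4\delta,5\delta]$. Apply (4.4) with the times $3\delta$ and $\sigma_b(5\delta)$, and with $KN$ in place of $K$. For $K\ge1$ and large $N$ this gives
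$$\mathbb P\big(Y^*(3\delta)>25KN\delta^2\big)\le2\,\mathbb P\big(N\mathsf y_1(t+4\delta)\le2C_1/K\big),$$
which proves the claim.

**Step 2: $Y^*(\delta)/(N\delta^2)$ is concentrated.** Shifting the Brownian motions by a Cameron–Martin vector $h$ adds $\dot h_j$ to the drift of $R_j$. By Lemma 3.1, this changes $R_j=\sqrt{2Y_j}$ by at most
$$e^{bt}\int_0^t\max_i|\dot h_i|\le e^{bt}\sqrt t\,\|h\| .$$
The constant does not depend on $N$. Let $r_j$ be a median of $R_j$. Gaussian concentration [5, Section 4.5] and a union bound give $\max_j|R_j-r_j|\le\log N$ with probability tending to one.

Put
$$\gamma_N=\frac1{N\delta^2}\max_{j\le N}\,(j\delta-r_j^2/2)^+ .$$
Each map $r\mapsto(j\delta-r^2/2)^+$ is $\sqrt{2N\delta}$-Lipschitz, and $\sqrt{N\delta}\log N=o(N\delta^2)$. So $Y^*(\delta)/(N\delta^2)-\gamma_N\to0$ in probability. By Step 1, $\gamma_N$ is bounded.

**Step 3: comparison.** Suppose $\gamma_N\to\gamma$. The function $Y^*$ is convex, nonnegative and nondecreasing, so on $[0,2\delta]$ its slope is at most $Y^*(3\delta)/\delta$. Since $\sigma_{\pm b}(\delta)=\delta+O(\delta^2)$, we get
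$$\frac{Y^*(\sigma_{\pm b}(\delta))}{N\sigma_{\pm b}(\delta)^2}\longrightarrow\gamma\quad\text{in probability}.$$
With Step 1, this shows that (2.1) holds in probability for $x^N=NY$ and $u_N^\pm=N\sigma_{\pm b}(\delta)$.

The process $N\mathsf y(t+s/N)$ lies between two processes which, given $Y$, are distributed as
$$e^{\pm b(\delta+s/N)}\,\mathsf x\big(N\sigma_{\pm b}(\delta+s/N);NY\big).$$
The prefactor tends to $1$, and the time argument is $u_N^\pm+s+o(1)$, locally uniformly in $s$. By Theorem 1.3, both processes converge in law to $\mathsf X^{\mathfrak d_{0,\gamma}}$. Any joint limit consists of two ordered processes with the same law, which must coincide. So the process between them has the same limit.

For the last assertion, compare from above starting at time $0$. Take $x^N=N\mathsf y(0)$ and $u_N=N\sigma_b(t)$. Then $(x^N)^*(2u_N)\le2Nu_N$, so under the stated hypothesis (2.1) holds along subsequences with a positive limit. Hence $N\mathsf y_1(t)$ is tight, and $\gamma>0$. ∎

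## 7 Proof of Theorem 1.6

By monotonicity in $\nu$, it suffices to treat integer $\nu$. Throughout this section, $u$ is the height coordinate of (1.5).

### 7.1 Steepest descent

For $j\ge n$ put
$$F(j,x;n,y)=\partial_y^{\,j+1-n}p_{j+1}(x,y),\qquad G(j,x;n,y)=e^{-\mathsf L_n}\frac{(x-y)^{j-n}}{(j-n)!},$$
where $\mathsf L_n$ acts on $y$. Let $E(w)=e^{x(w-1)+y(1-w)/w}\,w^{\nu+n}(1-w)^{j+1-n}$. The series for $p_{j+1}$ and the generating function of the Laguerre polynomials give
$$F=\frac1{2\pi\mathrm i}\oint_{\Gamma_0}E(w)\frac{dw}{w^2},\qquad G=\frac1{2\pi\mathrm i}\oint_{\Gamma_1}\frac{dw}{E(w)}.\tag{7.1}$$
Here $\Gamma_0$ encircles $0$ anticlockwise, and $\Gamma_1$ encircles $1$, but not $0$, clockwise. Define
$$\hat F=\frac{\omega^2F}{\varepsilon E(\omega)},\qquad\hat G=\frac{E(\omega)G}{\varepsilon},\qquad\mathbf S_r(z)=\frac1{2\pi\mathrm i}\int e^{\zeta^3/3+r\zeta^2+z\zeta}d\zeta=e^{2r^3/3-rz}\operatorname{Ai}(r^2-z),$$
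where the last contour is the usual Airy contour.

**Lemma 7.1.** *Use the coordinates (1.5), with $r,\rho$ in a bounded set. Then*
$$\hat F-\mathbf S_{r-\rho}(v-u)\to0,\qquad\hat G-\mathbf S_{\rho-r}(v-u)\to0,$$
*uniformly for bounded $u,v$. For every $A>0$ there is $C$ such that, for large $N$ and all $x,y>0$,*
$$|\hat F|+|\hat G|\le C\,\mathsf e(v)\,\mathsf e(-u),\qquad\mathsf e(v)=\begin{cases}e^{Av},&v\le0,\\ e^{Cv^{3/2}},&v>0.\end{cases}$$
*The constants are locally uniform in $(\xi,\kappa)$.*

*Proof.* **Contours.** For $0<q\le1$, let $\Psi_q$ be $\Psi$ with $\eta$ replaced by $q^2\eta$. On the circle $w=q\omega e^{\mathrm i\vartheta}$, the function $\operatorname{Re}\Psi_q$ is strictly concave in $\cos\vartheta$. Its derivative at $\cos\vartheta=1$ is
$$q\omega\Big(\xi+\frac\eta{\omega^2}-\frac{1-\kappa}{(1-q\omega)^2}\Big).$$
This vanishes for $q=1$ by (1.4), so it is nonnegative for all $q$. Hence $\operatorname{Re}\Psi_q$ has a strict maximum on this circle at $q\omega$.

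On the circle $|w-1|=\lambda$, put $D=|w|^2$. Then
$$2D^2\frac{d}{dD}\operatorname{Re}\Psi=\xi D^2+\kappa D-\eta(1-\lambda^2).$$
This is increasing in $D$ and vanishes at $D=\omega^2$, by (1.4). So $\operatorname{Re}\Psi$ has a strict minimum on this circle at $\omega$.

Near $\omega$ we have $\operatorname{Re}\Psi(\omega+de^{\mathrm i\vartheta})=\Psi(\omega)-c_0d^3\cos3\vartheta+O(d^4)$ with $c_0>0$. For a fixed small $d$, this is decreasing in $\vartheta\in[2\pi/5,3\pi/5]$.

Let $\Gamma_0$ and $\Gamma_1$ be the circles $|w|=\omega$ and $|w-1|=\lambda$, modified inside the disc $|w-\omega|\le d$ as follows. They leave $\omega$ along segments with angles $\pm3\pi/5$ and $\pm2\pi/5$ respectively, and return to the circles along the boundary of the disc.

Put $\zeta=(w-\omega)/\varepsilon$ and $\tilde\zeta=\zeta\omega/w$. Then
$$\begin{aligned}&\text{on }\Gamma_0:&&N\operatorname{Re}(\Psi(w)-\Psi(\omega))\le-c|\zeta|^3,&&\operatorname{Re}\zeta\le-c|\zeta|,\\&\text{on }\Gamma_1:&&N\operatorname{Re}(\Psi(w)-\Psi(\omega))\ge c|\zeta|^3,&&\operatorname{Re}\zeta,\ \operatorname{Re}\tilde\zeta\ge c|\zeta|.\end{aligned}$$
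On the two segments of $\Gamma_0$ we also have $\operatorname{Re}\tilde\zeta\le-c|\zeta|$.

**Convergence.** Substituting (1.5) gives
$$\frac{E(w)}{E(\omega)}=\exp\Big(N(\Psi(w)-\Psi(\omega))-v\zeta+u\tilde\zeta+Q_N(\zeta)\Big).$$
Here $Q_N=O(1+|\zeta|^2)$ on the contours, uniformly in $u,v$. For bounded $\zeta$ we have $Q_N=(r-\rho)\zeta^2+o(1)$ and $N(\Psi(w)-\Psi(\omega))\to-\zeta^3/3$. Dominated convergence gives both limits.

**Bounds.** Cut the corner of each contour at $\omega$ by a vertical segment on which $|\operatorname{Re}\zeta|$ is a large constant. The inequalities for $\operatorname{Re}\zeta$ and $\operatorname{Re}\tilde\zeta$ then hold with $A$ in place of $c|\zeta|$. This gives the factors $e^{Av}$ for $v\le0$ and $e^{-Au}$ for $u\ge0$. For the opposite signs, use $|v||\zeta|\le\frac c4|\zeta|^3+C|v|^{3/2}$, and similarly for $u$.

This leaves the part of $\Gamma_0$ away from the segments, when $u\ge0$. There $|\zeta|\asymp N^{1/3}$. If $u\le c_1N^{2/3}$ with $c_1$ small, then $u|\tilde\zeta|+Au\le\frac c4|\zeta|^3$, which suffices.

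If $u>c_1N^{2/3}$, write $y=q^2N\eta$, so that $q\le1-c_2$ for some $c_2>0$. Integrate over $|w|=q\omega$ instead. The function $w\Psi_q'(w)$ is concave on $(0,1)$. It is at least $(1-q)\kappa$ at $q\omega$, and equals $(1-q^2)\eta/\omega$ at $\omega$. So $\Psi_q(\omega)-\Psi_q(q\omega)\ge c\log(1/q)$. On this circle, therefore,
$$|E(w)/E(\omega)|\le q^{\,cN-CN^{2/3}}\,e^{CN^{2/3}}\,e^{-v\operatorname{Re}\zeta},\qquad-\operatorname{Re}\zeta\asymp N^{1/3}.$$
Since $y>0$ forces $u\le CN^{2/3}$, the bound follows as before. All choices can be made locally uniformly in $(\xi,\kappa)$. ∎

### 7.2 Profiles supported in a bounded window

Suppose first that all indices on which $\mathfrak f_N$ is defined by $x^N$ have $|r|\le L$. Then $\mathfrak f_N\le C_0$ for some constant $C_0$. Write $x=x^N$, and let $J$ be the index closest to $r=-L-1$.

We rewrite (3.1), as in [14, 15]. By (7.1), for $j\le J$,
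$$\partial_y^{\,j-n}p_j(x_j,y)=\int_{x_j<s_j<\dots<s_J}F(J,s_J;n,y)\,ds_j\cdots ds_J .$$
Combine this with (3.2). For $0<y'\le x_{n'}$, the sum $\sum_j\partial_y^{\,j-n}p_j(x_j,y)\,\mathsf q_{n',j}(y')$ is the integral of $F(J,s_J;n,y)$ over all sequences $y'<s_{n'}<\dots<s_J$ with $s_k>x_k$ for some $k$. The index $j$ records the smallest such $k$.

Decompose instead according to the largest such $k$, which we call $\sigma$. It lies in the window, because $x$ is constant below the window. Integrating out the earlier variables gives $(s_\sigma-y')^{\sigma-n'}/(\sigma-n')!$. The resulting identity is polynomial in $y'$, so it holds for all $y'$. Applying $e^{-\mathsf L_{n'}}$ gives
$$K+\mathsf V=\int_0^\infty F(J,s;n,y)\;\mathbf E_s\big[\lambda^{\sigma-J}e^{\lambda(s-S_\sigma)}G(\sigma,S_\sigma;n',y')\big]\,ds .$$
Now $S_J=s$, and the differences $S_k-S_{k-1}$ are independent exponential variables of rate $\lambda$. The index $\sigma$ is the largest $k$ with $S_k>x_k$, and the bracket is zero if there is none.

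In the coordinates (1.5), this walk becomes a centred walk $B_N(r)$ with steps $\varepsilon(E_k-1)/\lambda$. It converges to a Brownian motion $B$ with variance $2$ per unit time. The index $\sigma$ corresponds to the first $r=\tau_N$ with $B_N(r)<\mathfrak f_N(r)$.

Multiply the kernel by $(\lambda/\omega)^{n-n'}e^{-\lambda(y-y')/\omega}$, which is a conjugation, and change variables to $u,u'$. The kernel becomes
$$-\hat{\mathsf V}+\int\hat F(r_J,v;\rho,u)\;\mathbf E_v\big[\hat G(\tau_N,B_N(\tau_N);\rho',u');\tau_N<\infty\big]\,dv .\tag{7.2}$$
For $\rho<\rho'$, $\hat{\mathsf V}$ is a centred and rescaled gamma density in $u'-u$, and otherwise it vanishes. It converges locally uniformly to the kernel of $e^{(\rho'-\rho)\partial^2}$. By log-concavity it is at most $Ce^{-A|u-u'|}$.

Since $\mathbf Ee^{-\theta(E_1-1)}\le e^{\theta^2/2}$ for $\theta\ge0$, Doob's inequality gives $\mathbf P_v(\tau_N<\infty)\le e^{-c((v-C_0)^+)^2}$. Also $B_N(\tau_N)\le C_0$. By Lemma 7.1, the integrand in (7.2) is therefore bounded by
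$$C\,\mathsf e(v)\,e^{-c((v-C_0)^+)^2}\,\mathsf e(-u)\,\mathsf e(-u'),\tag{7.3}$$
which is integrable in $v$. By Lemmas 4.1 and 7.1, (7.2) converges pointwise to
$$-e^{(\rho'-\rho)\partial^2}(u,u')\mathbf 1_{\rho<\rho'}+\int\mathbf S_{-L-1-\rho}(v-u)\;\mathbf E_{B(-L-1)=v}\big[\mathbf S_{\rho'-\tau}(B(\tau)-u');\tau<\infty\big]\,dv,$$
where $\tau$ is the hitting time of the hypograph of $\mathfrak f$.

This is the kernel of the KPZ fixed point at time $1$ for one-sided data [14, (4.2)], with the origin shifted to $-L-1$. Its Fredholm determinant on $\bigcup_i\{\rho_i\}\times(u_i,\infty)$ is the probability that the KPZ fixed point is at most $u_i$ at each $\rho_i$.

To pass to determinants, let $\rho_1<\dots<\rho_m$ and take $A=m+1$. Multiply the block $(i,i')$ by $e^{iu-i'u'}$, which is again a conjugation. Every entry is then bounded by $Ce^{-u'}$, so the Fredholm series converge by Hadamard's inequality. This proves the theorem for bounded windows.

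The same estimates give a tail bound. If $\mathfrak f_N\le-H$ with $H\ge0$, then (7.3) gains a factor $e^{-H}$. So for a single $n$ with $\rho$ bounded, and $U\ge0$,
$$\mathbb P\big(\text{the height of }(n,\mathsf x_n(1))\text{ exceeds }-U\big)\le Ce^{-H+CU^{3/2}}.\tag{7.4}$$

### 7.3 Removing the window

Split the indices $|j-N|\le k_N$ into the central block $|r|\le L$ and blocks $r\in[\ell,\ell+1]$ outside it, with $\ell\in\mathbb Z$. To each block attach the configuration which equals $x^N$ on it, is infinite at larger indices, and is constant at smaller ones. Their minimum is $x^N$. By (P2), the height at time $1$ is the maximum of the heights produced by the blocks.

For $a$ near $1$, replace the coefficient $1-\kappa$ in $\Psi$ by $a-\kappa$. Keep $\kappa$ and $\eta$ fixed, and choose $\xi(a)$ so that there is a double critical point $\omega(a)$. The second equation of (1.4) gives $\omega'(a)<0$. Differentiating $\Psi'(\omega(a))=0$ gives $\xi'(a)=1/(1-\omega(a))$. Hence
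$$\xi(a)\le\xi+(a-1)/\lambda-c(a-1)^2 .$$

For the block $\ell$, choose $aN$ to be one of its indices. Then $|a-1|\asymp|\ell|N^{-1/3}=o(1)$. Use the coordinates (1.5) with $N$ replaced by $aN$ and $(\xi,\eta,\kappa)$ replaced by $(\xi(a),\eta,\kappa)/a$.

In these coordinates the block lies in a bounded window, and its heights are at most $C|\ell|-c\ell^2$. A point with bounded original coordinates $(\rho,u)$ still has bounded $\rho$, and its new height is $O(|\ell|)$. By (7.4), the block exceeds this height with probability at most $Ce^{-c'\ell^2}$. So the outer blocks change the distribution function by at most $Ce^{-c'L^2}$, uniformly in large $N$.

Along a subsequence, for every integer $L$, the central profile converges to some $\mathfrak f^L\le\mathfrak f$ which agrees with $\mathfrak f$ on $(-L,L)$. Section 7.2 applies to it. As $L\to\infty$, the KPZ fixed point started from $\mathfrak f^L$ converges to the one started from $\mathfrak f$, by its continuity in the initial condition under a uniform linear bound [14, Section 4]. The limit does not depend on the subsequence, and the theorem follows. ∎
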